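\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\BB}{\mathbb B}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\noindent}

\title{Uniqueness and non-uniqueness in quasilinear elliptic problems\\ with general growth and measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

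\begin{document}
\maketitle

\begin{abstract}
Dirichlet and Neumann problems are studied for quasilinear elliptic equations with measurable coefficients, regularly varying Orlicz growth of index $p$, and an arbitrary finite measure as datum. Approximable solutions are shown to be unique for asymptotically homogeneous operators and, under the natural ellipticity conditions, without any homogeneity if $p\le4$. The exponent $4$ is optimal: whenever $4<p<n$, there is an Euler equation of $p$-Laplacian type that has infinitely many approximable solutions with the same Dirac mass as datum.
\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{\emph{Keywords:} quasilinear elliptic equations, measure data, Orlicz spaces, approximable solutions, uniqueness, divergence-free truncation.}}

\section{Introduction}

The subject of this paper is the uniqueness of solutions to the Dirichlet problem
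\begin{equation}\label{dir}
\begin{cases}-\dv\A(x,\nabla u)=\mu&\text{in }\Omega\\ u=0&\text{on }\partial\Omega,\end{cases}
\end{equation}
and to the Neumann problem
\begin{equation}\label{neu}
\begin{cases}-\dv\A(x,\nabla u)=\mu&\text{in }\Omega\\ \A(x,\nabla u)\cdot\nu=0&\text{on }\partial\Omega.\end{cases}
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is a domain of finite measure, and $\mu$ is a signed measure on $\Omega$ with finite total variation. The Carath\'eodory function $\A:\Omega\times\R^n\to\R^n$ satisfies, for a.e.\ $x$ and all $\xi\neq\xi'$,
\begin{gather}
\A(x,\xi)\cdot\xi\ge B(|\xi|),\qquad |\A(x,\xi)|\le C\big(b(|\xi|)+1\big),\label{growth}\\
\big(\A(x,\xi)-\A(x,\xi')\big)\cdot(\xi-\xi')>0,\label{mon}
\end{gather}
where $b(t)=B(t)/t$, and $B$ is a finite-valued Young function such that
\begin{equation}\label{indices}
1<i_B=\inf_{t>0}\frac{tB'(t)}{B(t)}\le s_B=\sup_{t>0}\frac{tB'(t)}{B(t)}<\infty .
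\end{equation}
This is the framework of Cianchi and Maz'ya \cite{CM}, with a bounded additive term in the growth condition. They construct approximable solutions, that is, limits of solutions to problems with regular data, and prove that these are unique when $\mu\in L^1(\Omega)$. They leave uniqueness open for general measures.

For $B(t)=t^p$ the question goes back to the existence theory of \cite{BG}. Uniqueness is classical for integrable data \cite{BBGGPV,Da} and for measures that vanish on sets of zero capacity \cite{BGO}. It is also known for $p=2$ and for $p=n$ under natural structure conditions \cite{DHM,GIS}; see \cite{DMOP} for conditional results and \cite{DKM} for the history. Two very recent papers deal with arbitrary measures. Hara \cite{Ha} proves uniqueness of renormalized solutions for the $p$-Laplacian. De Filippis, Kuusi and Mingione \cite{DKM} prove uniqueness of renormalized and approximable solutions for $p>2$, for strongly monotone fields that approach a $(p-1)$-homogeneous one at a Dini rate. Homogeneity is essential to both proofs. For Orlicz growth, the results we know of concern integrable data or special classes of measures \cite{ACCZ,Ch,CGZ}.

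We find out when homogeneity is needed, and we go beyond power growth. Our uniqueness results hold when $B$ is regularly varying, namely when
\begin{equation}\label{rv}
\lim_{t\to\infty}\frac{B(\tau t)}{B(t)}=\tau^p\qquad\text{for every }\tau>0
\end{equation}
for some $p$, which is then larger than $1$. There are three conclusions.
\begin{itemize}
\item Uniqueness holds for asymptotically homogeneous operators, for every $p>1$ and with no rate of convergence. This covers the $B$-Laplacian with a measurable coefficient.
\item Under the natural ellipticity conditions, homogeneity can be dropped if $p\le4$. It cannot be dropped if $4<p<n$.
\item Under \eqref{growth}--\eqref{indices} alone, uniqueness fails for every $B$ that grows at most like $t^n$. Thus the question left open in \cite{CM} has a negative answer in every dimension.
\end{itemize}

The uniqueness proof does not use blow-ups or Wolff potentials. The difference of the fluxes of two solutions is divergence free, but it is not integrable enough to be tested with the difference of the solutions. We replace it by a divergence-free field of finite energy, which agrees with it outside a superlevel set of a supersolution. This is in the spirit of the solenoidal Lipschitz truncation of \cite{BDF} and of the use of Lipschitz truncations in \cite{DHM}, and it is implemented by averaging with a variable radius, as in \cite{Bu}. The exponent $4$ appears when the new field is written as the divergence of an antisymmetric matrix. In the asymptotically homogeneous case we also test with functions of the ratio of two solutions, a classical device \cite{DS} on which \cite{DKM,Ha} rely as well.

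The counterexample for $p>4$ uses a finite-step version of the bi-Lipschitz parametrization of generalized Grushin planes due to Romney and Vellis \cite{RV}. It is related to the loss of strong monotonicity under homogenization discussed in \cite{CG}. Non-uniqueness of Green functions in the different setting of weighted and metric spaces is treated in \cite{BBEZ}.

We do not know whether \eqref{rv} can be removed, nor whether a counterexample with $p>4$ can have continuous coefficients. Nonzero boundary values, and data whose mass reaches the boundary, are treated in \cite{DKM} and are not considered here.

\section{Function spaces}

The letter $C$ denotes constants that may change from line to line, and $f\approx g$ means that $f/g$ lies between two positive constants. Balls are denoted by $\BB_r(x)$, and $T_t(s)=\max\{-t,\min\{s,t\}\}$. We set
\[
\omega(t)=B(t)/t^2,\qquad \zeta(s)=\min\{1,(2-s)^+\}.
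\]

By \eqref{indices}, $B(t)/t^{i_B}$ is non-decreasing and $B(t)/t^{s_B}$ is non-increasing. Hence $b$ is an increasing homeomorphism of $[0,\infty)$, $b\approx B'$, and the Young conjugate $\widetilde B$ satisfies $\widetilde B(b(t))\approx B(t)$. Moreover, $b(s)t\le B(s)+B(t)$, and for every $\ep>0$
\begin{equation}\label{young}
b(s)t\le\ep B(s)+C_\ep B(t),\qquad b(s)t\le C_\ep B(s)+\ep B(t).
\end{equation}
The Hardy--Littlewood maximal operator $\mathcal M$ fulfills \cite[Chapter 1]{KK}
\begin{equation}\label{max}
\int_{\R^n}\widetilde B(\mathcal Mf)\,dx\le C\int_{\R^n}\widetilde B(|f|)\,dx .
\end{equation}

If \eqref{rv} holds, then the limit is locally uniform in $\tau$, and
\begin{equation}\label{rv1}
B(\tau t)\le2\tau^pB(t)+C_\tau\qquad\text{for }t\ge0.
\end{equation}
Also, for every $p_1<p$ and $c>0$ there is $C$ such that
\begin{equation}\label{potter}
B(s)/s^{p_1}\le C\,B(t)/t^{p_1}\qquad\text{for }c\le s\le t;
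\end{equation}
see \cite[Section 1.5]{BGT}.

The Orlicz--Sobolev spaces $W^{1,B}(\Omega)$ and $W^{1,B}_0(\Omega)$ are defined as in \cite{CM}. The classes $\mathcal T^{1,B}(\Omega)$ and $\mathcal T_0^{1,B}(\Omega)$ consist of the measurable functions $u$ whose truncations $T_t(u)$ belong to the respective space for every $t>0$. For such functions, $\nabla u$ is defined by $\nabla T_t(u)=\one_{\{|u|<t\}}\nabla u$. We write $\Omega\in\mathcal G_{1/\sigma'}$ if $\Omega$ satisfies a relative isoperimetric inequality with exponent $1/\sigma'$, where $\sigma\ge n$.

\section{Main results}

\begin{definition}\label{def}
A measurable function $u:\Omega\to\R$ is an \emph{approximable solution} to \eqref{dir} if there are $f_k\in L^1(\Omega)\cap(W_0^{1,B}(\Omega))'$ such that
\begin{equation}\label{narrow}
\int_\Omega\varphi f_k\,dx\to\int_\Omega\varphi\,d\mu\qquad\text{for every bounded continuous }\varphi\text{ on }\Omega,
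\end{equation}
and the weak solutions $u_k$ with data $f_k$ converge to $u$ a.e. For problem \eqref{neu}, one requires instead that $f_k\in L^1(\Omega)\cap(W^{1,B}(\Omega))'$ have mean value zero, and the $u_k$ may be normalized by additive constants.
\end{definition}

The positive and negative parts of $f_k$ are allowed to cancel in the limit. Condition \eqref{narrow} is the one used in \cite{CM} for the Neumann problem. For the Dirichlet problem, only compactly supported $\varphi$ are used there. In general domains this is too weak for a trivial reason: in a punctured ball, data concentrating at the puncture would approximate $\mu=0$, while the solutions tend to a Green function. Our counterexamples comply with both definitions.

Three structure conditions come into play. In each of them $x$ ranges over a set of full measure, and $s=|\xi|+|\xi'|$.

\begin{itemize}
\item[(N)] \emph{Natural ellipticity.} For large $s$,
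\begin{align*}
\big(\A(x,\xi)-\A(x,\xi')\big)\cdot(\xi-\xi')&\ge C^{-1}\omega(s)|\xi-\xi'|^2,\\
|\A(x,\xi)-\A(x,\xi')|&\le C\omega(s)|\xi-\xi'|.
\end{align*}
\item[(U)] \emph{Uniform continuity and monotonicity.} For every $\ep>0$ there is $\delta>0$ such that, if $s\ge1/\delta$, then
\begin{align*}
|\xi-\xi'|\le\delta s&\ \Longrightarrow\ |\A(x,\xi)-\A(x,\xi')|\le\ep b(s),\\
|\xi-\xi'|\ge\ep s&\ \Longrightarrow\ \big(\A(x,\xi)-\A(x,\xi')\big)\cdot(\xi-\xi')\ge\delta B(s).
\end{align*}
\item[(H)] \emph{Asymptotic homogeneity.} As $|\xi|\to\infty$, uniformly in $x$ and in $\tau\in[\frac12,2]$,
\[
\A(x,\tau\xi)-\tau^{p-1}\A(x,\xi)=o\big(b(|\xi|)\big).
\]
\end{itemize}
Clearly, (N) implies (U).

\begin{theorem}\label{thmdir}
Let $\Omega$ be any domain with $|\Omega|<\infty$. Assume \eqref{growth}--\eqref{rv}, and one of the following:
\begin{itemize}
\item[\rm(i)] {\rm(U)} and {\rm(H)} hold;
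\item[\rm(ii)] {\rm(N)} holds and $p\le4$;
\item[\rm(iii)] {\rm(N)} holds and $B(t)\ge ct^n$ for some $c>0$ and large $t$.
\end{itemize}
Then, for every signed measure $\mu$ with finite total variation, problem \eqref{dir} has exactly one approximable solution $u$. For every sequence of data as in Definition \ref{def}, $u_k\to u$ and $\nabla u_k\to\nabla u$ in measure.
\end{theorem}

\begin{theorem}\label{thmneu}
Let $\A$, $B$ and $\mu$ be as in Theorem \ref{thmdir}. Assume that $\Omega\in\mathcal G_{1/\sigma'}$ for some $\sigma\ge n$, and that $\mu(\Omega)=0$. Then problem \eqref{neu} has exactly one approximable solution, up to additive constants.
\end{theorem}

These solutions have the Marcinkiewicz regularity described in \cite[Theorems 3.6 and 3.11]{CM}.

\begin{example}
Let $B\in C^1$ be strictly convex and satisfy \eqref{indices} and \eqref{rv}. For instance, $B(t)$ may equal $t^p(\log t)^\beta$ near infinity, with any $p>1$ and $\beta\in\R$. Let
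\[
\A(x,\xi)=a(x)B'(|\xi|)\,\xi/|\xi|,
\]
with $a$ measurable and $1\le a\le C$. By the monotone density theorem \cite[Theorem 1.7.2]{BGT}, $\A(x,t\xi)/B'(t)\to a(x)|\xi|^{p-2}\xi$ as $t\to\infty$, locally uniformly in $\xi$. Hence (i) holds. The fields of \cite{DKM} that vanish at $\xi=0$ also satisfy (i). On the other hand, $\A(x,\xi)=a(x)(1+\ep\sin\log|\xi|)|\xi|^{p-2}\xi$, with small $\ep\ne0$, satisfies (N) but not (H).
\end{example}

The restriction $p\le4$ in (ii) is sharp, even for Euler equations.

\begin{theorem}\label{thmfour}
Let $4<p<n$ and $\Omega=\BB_1(0)$. There is a function $L(x,\xi)$, measurable in $x$ and of class $C^2$ in $\xi$, with $\nabla_\xi L(x,0)=0$ and
\begin{equation}\label{hess}
C^{-1}|\xi|^{p-2}I\le\nabla^2_\xi L(x,\xi)\le C|\xi|^{p-2}I,
\end{equation}
such that problem \eqref{dir}, with $\A=\nabla_\xi L$ and $\mu=\delta_0$, has infinitely many approximable solutions. Each of them is obtained from nonnegative data.
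\end{theorem}

By the stability theorem \cite[Theorem 3.4]{DMOP}, these are also renormalized solutions. In particular, the asymptotic homogeneity assumed in \cite{DKM} cannot be omitted. Since \eqref{hess} implies (N), Theorems \ref{thmdir} and \ref{thmfour} settle the case of power growth.

\begin{corollary}
Let $p>1$. Approximable solutions to \eqref{dir} are unique for all $\Omega$, all $\mu$, and all $\A$ satisfying \eqref{growth}, \eqref{mon} and {\rm(N)} with $B$ a multiple of $t^p$, if and only if $p\le4$ or $p\ge n$.
\end{corollary}

Our last result shows that strict monotonicity alone is not enough, in any dimension.

\begin{theorem}\label{thmbare}
Let $n\ge2$ and $\Omega=\BB_1(0)$. Assume that $B$ satisfies \eqref{indices}, and that $B(t)\le Ct^n$ for large $t$. Then there is $\A$ satisfying \eqref{growth} and \eqref{mon} such that problem \eqref{dir}, with $\mu$ a positive multiple of $\delta_0$, has two distinct approximable solutions.
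\end{theorem}

\section{Preliminary estimates}

Two known results will be used. The first one is contained in the proofs of \cite[Theorems 3.6 and 3.11]{CM}; see Steps 2--5 in Section 5 of that paper.

\begin{proposition}\label{compact}
Assume \eqref{growth}--\eqref{indices}, and let $\Omega\in\mathcal G_{1/\sigma'}$ in the Neumann case. Let $u_k$ be weak solutions, with median zero in the Neumann case, whose data are bounded in $L^1(\Omega)$. Then there is $u\in\mathcal T^{1,B}_0(\Omega)$, respectively $u\in\mathcal T^{1,B}(\Omega)$, such that along a subsequence $u_k\to u$ and $\nabla u_k\to\nabla u$ a.e., and $\A(x,\nabla u_k)\to\A(x,\nabla u)$ in $L^1(\Omega)$.
\end{proposition}

The second one is the weak Harnack inequality \cite[Theorem 1.3]{Li}. Under \eqref{growth} and \eqref{indices}, there are $\gamma\in(0,1)$ and $C$ such that every nonnegative weak supersolution $z$ in $\BB_{4r}$ satisfies
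\begin{equation}\label{wh}
\Big(\fint_{\BB_r}z^\gamma\,dx\Big)^{1/\gamma}\le C\Big(\operatorname*{ess\,inf}_{\BB_r}z+r\Big).
\end{equation}

We also need a scale-invariant version of the usual gradient estimate.

\begin{lemma}\label{higher}
There are $q>1$ and $C$, depending only on $n$, $i_B$ and $s_B$, with the following property. Let $z\in W^{1,B}(\BB_r)$, let $c$ be a median of $z$, and let $t_0>0$. If
\[
\fint_{\BB_r}B(|\nabla z|)\one_{\{|z-c|<rt\}}\,dx\le b(t_0)\,t\qquad\text{for }t\ge t_0,
\]
then $\big(\fint_{\BB_r}b(|\nabla z|)^q\,dx\big)^{1/q}\le Cb(t_0)$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $c=0$. The functions $y=B(T_t(z^\pm))$ vanish on half of the ball. By the Sobolev--Poincar\'e inequality in $W^{1,1}$ and \eqref{young},
\[
\|y\|_{n'}\le C\int b(T_t(z^\pm))|\nabla T_t(z^\pm)|\le\tfrac12\|y\|_{n'}+Cb(t_0)t .
\]
Hence $|\{|z|\ge t\}|\le C(b(t_0)/b(t))^{n'}$ for $t\ge t_0$. Fix $\theta\in(1/n',1)$. Given $\tau\ge1$, define $\lambda$ and $t$ by $b(\lambda)=\tau b(t_0)$ and $b(t)=\tau^\theta b(t_0)$. Then $t/\lambda\le\tau^{-(1-\theta)/(s_B-1)}$, and
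\[
|\{b(|\nabla z|)>\tau b(t_0)\}|\le|\{|z|\ge t\}|+\frac{Cb(t_0)t}{B(\lambda)}\le C\tau^{-\theta n'}+C\tau^{-1-\frac{1-\theta}{s_B-1}} .
\]
Both powers of $\tau$ have exponent less than $-1$, and the conclusion follows.
\end{proof}

\subsection*{Two solutions and their majorant}

In the rest of this section we assume \eqref{growth}--\eqref{rv} and (U). Let $u$ and $v$ be approximable solutions to the same problem, either \eqref{dir} or \eqref{neu}. Let $u_k,v_k$ be the approximating solutions, and $f_k,\bar f_k$ their data. By the stability for $L^1$ data \cite[Theorems 3.2 and 3.8]{CM} and a diagonal argument, we may assume that each of these data is a bounded function. By \eqref{narrow} and Prokhorov's theorem \cite[Theorem 8.6.2]{Bo}, the functions $\Lambda_k=|f_k|+|\bar f_k|$ are bounded in $L^1(\Omega)$ and uniformly tight. We pass to a subsequence as in Proposition \ref{compact}, and set
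\begin{gather*}
w=u-v,\qquad\Theta=|u|+|v|,\qquad g=|\nabla u|+|\nabla v|,\\
X=\A(x,\nabla u),\qquad Y=\A(x,\nabla v),\qquad F=X-Y,\qquad D=F\cdot\nabla w\ge0 .
\end{gather*}
A subscript $k$ denotes the same quantities for $u_k,v_k$. In the sense of distributions, $-\dv X=-\dv Y=\mu$, so that $\dv F=0$. Testing with truncations gives
\begin{equation}\label{energy}
\int_{\{|u_k-c|<t\}}B(|\nabla u_k|)+\int_{\{|v_k-c|<t\}}B(|\nabla v_k|)+\int_{\{|w_k|<t\}}D_k\le Ct
\end{equation}
for $c\in\R$ and $t>0$. By Fatou's lemma, the same bound holds for $u$, $v$ and $w$. By \eqref{energy} and Lemma \ref{higher},
\begin{equation}\label{morrey}
\fint_{\BB_r}|F|\le Cr^{1-n}\qquad\text{for every ball }\BB_r\subset\Omega .
\end{equation}

Condition (U) is used through the inequality
\begin{multline}\label{U}
|\A(x,\xi)-\A(x,\xi')|\,y+b(y)|\xi-\xi'|\\
\le\ep\big(B(s)+B(y)\big)+C_\ep\big(1+(\A(x,\xi)-\A(x,\xi'))\cdot(\xi-\xi')\big),
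\end{multline}
where $s=|\xi|+|\xi'|$, $y\ge0$ and $\ep>0$. When $s$ is large and $|\xi-\xi'|/s$ is small, \eqref{U} follows from the first implication in (U). In the other cases, $B(s)$ is bounded by the last term of \eqref{U}, and \eqref{young} applies.

Fix $x_0$ and $R$, set $Q_j=\BB_{jR}(x_0)$, and assume that $Q_{20}\Subset\Omega$. From now on, constants may depend on $R$ and on the approximating sequences.

\begin{lemma}\label{majorant}
There exist $\Gamma\in\mathcal T^{1,B}(Q_{20})$ and $H\in L^q(Q_{20})$ such that $\Theta\le\Gamma<\infty$ and $|X|+|Y|\le CH$ a.e., and the following inequalities hold for $t\ge1$ and $\BB_{4r}\subset Q_{20}$:
\begin{gather}
\int_{\{\Gamma<t\}}\big(B(|\nabla\Gamma|)+\widetilde B(H)\big)\le Ct,\label{G1}\\
\Big(\fint_{\BB_r}H^q\Big)^{1/q}\le C\fint_{\BB_{2r}}H,\qquad
\fint_{\BB_r}\widetilde B(H)\one_{\{\Gamma<t\}}\le C\Big(\frac tr\fint_{\BB_{2r}}H+1\Big),\label{G2}\\
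\Big(\fint_{\BB_r}\Gamma^\gamma\Big)^{1/\gamma}\le C\Big(\operatorname*{ess\,inf}_{\BB_r}\Gamma+1\Big).\label{G3}
\end{gather}
\end{lemma}

\begin{proof}
Let $z=u_k^+$, and let $\Gamma^1_k\in z+W_0^{1,B}(Q_{20})$ solve $-\dv\A(x,\nabla\Gamma^1_k)=\Lambda_k$. By comparison, $e=\Gamma_k^1-z\ge0$. Test the equation for $u_k$ with $T_t(e)T_\ep(z)/\ep$, use \eqref{energy}, and let $\ep\to0$. This gives $\int\A(x,\nabla z)\cdot\nabla T_t(e)\ge-Ct$. Consequently,
\[
\int_{\{e<t\}}\big(\A(x,\nabla\Gamma_k^1)-\A(x,\nabla z)\big)\cdot\nabla e\le Ct .
\]
On $\{\Gamma^1_k<t\}$ both $e$ and $z$ are less than $t$. Thus \eqref{growth}, \eqref{young} and \eqref{energy} yield
\begin{equation}\label{enG}
\int_{\{\Gamma^1_k<t\}}B(|\nabla\Gamma^1_k|)\le Ct\qquad\text{for }t\ge1 .
\end{equation}
The Poincar\'e inequality for $T_t(\Gamma^1_k)-T_t(z)$ now shows that $|\{\Gamma_k^1>t\}|\le|\{z>t/2\}|+Ct^{1-i_B}$. By Rellich's theorem, a subsequence of $\Gamma^1_k$ converges a.e.\ to a finite function.

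Define $\Gamma_k^2,\Gamma_k^3,\Gamma_k^4$ in the same way from $v_k^+$, $u_k^-$ and $v_k^-$, using the field $-\A(x,-\xi)$ for the last two. Let $\Gamma$ be the a.e.\ limit of $\Gamma_k=\sum_i\Gamma^i_k$. Inequality \eqref{G3} follows from \eqref{wh}, applied to each $\Gamma_k^i$, and Fatou's lemma.

Set $H_k=1+\sum_yb(|\nabla y|)$, where $y$ runs over the six functions $u_k$, $v_k$, $\Gamma_k^i$. Their medians on $Q_{20}$ are bounded. By \eqref{energy}, \eqref{enG} and Lemma \ref{higher}, $H_k$ is bounded in $L^q(Q_{20})$. Let $H$ be a weak limit.

Let $\phi$ be a standard cut-off between $\BB_r$ and $\BB_{2r}$. The equation for $\Gamma_k^1$ gives $\int\phi\Lambda_k\le Cr^{-1}\int_{\BB_{2r}}H_k$. Testing the equation for each $y$ with $\phi T_t(y-c)$, we then obtain
\[
\fint_{\BB_r}B(|\nabla y|)\one_{\{|y-c|<t\}}\le C\frac tr\fint_{\BB_{2r}}H_k .
\]
All six functions are less than $t$ in absolute value on $\{\Gamma_k<t\}$. Together with Lemma \ref{higher}, this proves \eqref{G1} and \eqref{G2} for $\Gamma_k$ and $H_k$. These inequalities pass to the limit by convexity, since $H_k\one_{\{\Gamma_k<t\}}$ converges weakly to $H$ in $L^1(\{\Gamma<t\})$.
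\end{proof}

Set $\Gamma_*(x)=\lim_{r\to0}\operatorname{ess\,inf}_{\BB_r(x)}\Gamma$. This function is lower semicontinuous. By \eqref{G3}, we have $\Gamma_*\le\Gamma\le C(\Gamma_*+1)$ a.e., and
\begin{equation}\label{G4}
\fint_{\BB_r(x)}\Gamma^\gamma\le C(\Gamma_*(x)+1)^\gamma\qquad\text{for }x\in\overline{Q_6},\ r\le3R .
\end{equation}

The next lemma is our main tool.

\begin{lemma}\label{trunc}
For every large $M$ there is a divergence-free field $F^M$ in $Q_4$ such that $F^M=F$ a.e.\ on $Q_4\cap\{\Gamma\le M\}$,
\begin{equation}\label{T1}
\int_{Q_4}\widetilde B(|F^M|)\le CM,\qquad\|F^M\|_{L^q(Q_4)}\le C,
\end{equation}
and
\begin{equation}\label{T2}
\int_{\BB_r(y)\cap Q_4}|F^M|\le Cr^n\min\{b(M/r),r^{1-n}\}\qquad\text{for }y\in Q_4,\ r\le8R .
\end{equation}
\end{lemma}

\begin{proof}
The set $E_M=\{x\in\overline{Q_6}:\Gamma_*(x)\le M\}$ is compact. If $M$ is large, then $d=\operatorname{dist}(\cdot,E_M)\le R/10$ on $Q_5$.

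We first estimate $a(r)=\fint_{\BB_r(x)}H$ for $x\in E_M$. Let $H^M=H\one_{\{\Gamma<LM\}}$, extended by zero outside $Q_{20}$. Choose $L$, independent of $M$, so large that $\Gamma<LM$ a.e.\ on $E_M$ and, by \eqref{G2}, \eqref{G4} and H\"older's inequality,
\begin{equation}\label{absorb}
a(r)\le\fint_{\BB_r(x)}H^M+\tfrac14a(2r)\qquad\text{for }r\le3R .
\end{equation}
Young's inequality $H\,M/r\le\ep\widetilde B(H)+C_\ep B(M/r)$ and the second bound in \eqref{G2} show that $\fint_{\BB_r(x)}H^M\le\frac14a(2r)+Cb(M/r)$. Since $a\le C$ on $[3R,6R]$, iteration of \eqref{absorb} gives
\begin{equation}\label{aest}
a(r)\le C\sup_{\rho\ge r}\fint_{\BB_\rho(x)}H^M+C\qquad\text{and}\qquad a(r)\le Cb(M/r)\qquad\text{for }r\le3R .
\end{equation}

For $\varphi\in C_c^\infty(Q_4)$, define
\[
S\varphi(x)=\fint_{\BB_1(0)}\varphi\big(x+\tfrac14d(x)y\big)\,dy .
\]
This function is Lipschitz and has compact support in $Q_5$. Let $Z$ be one of $X$, $Y$, $F$. Since $\nabla d=0$ a.e.\ on $E_M$, differentiation and Fubini's theorem give
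\begin{equation}\label{dual}
\int Z\cdot\nabla S\varphi=\int Z^M\cdot\nabla\varphi,
\end{equation}
where
\[
Z^M(y)=Z(y)\one_{E_M}(y)+\int_{\{x:\,|x-y|<d(x)/4\}}\Big(Z(x)+\big(Z(x)\cdot\nabla d(x)\big)\frac{y-x}{d(x)}\Big)\frac{dx}{|\BB_{d(x)/4}|}.
\]
In particular, $\dv F^M=0$. In the last integral, $\frac45d(y)<d(x)<\frac43d(y)$. Hence $Z^M=Z$ on $E_M$, and
\begin{equation}\label{ZM}
|Z^M(y)|\le C\fint_{\BB_{d(y)/3}(y)}|Z|\qquad\text{for }y\notin E_M .
\end{equation}
Apply \eqref{aest} at a point $x\in E_M$ nearest to $y$, with $r=2d(y)$. We obtain $|Z^M|\le C(\mathcal MH^M+1)$ off $E_M$. The same bound holds a.e.\ on $E_M$, where $H^M=H$. Thus \eqref{T1} holds for each $Z^M$, by \eqref{max}, \eqref{G1} and $H\in L^q$.

If $r\le d(y)/2$, then $d\ge r$ on $\BB_r(y)$, and \eqref{T2} follows from \eqref{ZM}, \eqref{aest} and \eqref{morrey}. If $d(y)/2\le r\le R/10$, then Fubini's theorem bounds the left-hand side of \eqref{T2} by $C\int_{\BB_{2r}(y)}|F|$. As $\BB_{2r}(y)\subset\BB_{4r}(x)$, estimates \eqref{aest} and \eqref{morrey} apply again. For $r\ge R/10$, use \eqref{T1}.
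\end{proof}

\subsection*{Energy estimates on level sets}

We call $G$ \emph{admissible} if it is a bounded Lipschitz function of $(x,u,v,\Gamma)$ that vanishes for $x$ outside a compact subset of $Q_4$.

\begin{lemma}\label{test}
Let $G$ be admissible.
\par\noindent{\rm(i)} If $G=0$ on $\{|w|\ge N\}$ for some $N$, and $F\cdot\nabla G\in L^1$, then $\int F\cdot\nabla G=0$.
\par\noindent{\rm(ii)} If $G=0$ on $\{|u|\ge N\}$ for some $N$, $X\cdot\nabla G\in L^1$, and $|G|\le\min\{1,\Gamma/M\}$, then $|\int X\cdot\nabla G|\le\ep(M)$. Here $\ep(M)$ is independent of $G$ and $N$, and tends to $0$ as $M\to\infty$. The same holds for $v$ and $Y$.
\end{lemma}

\begin{proof}
Let $\zeta_j=\zeta(\Gamma/j)$. Since $\Theta\le\Gamma$, the function $G\zeta_j$ belongs to $W^{1,B}$. It vanishes a.e.\ outside $E_{2j}$, together with its gradient.

(i) By Lemma \ref{trunc}, $\int F\cdot\nabla(G\zeta_j)=\int F^{2j}\cdot\nabla(G\zeta_j)=0$. By \eqref{U}, \eqref{energy} and \eqref{G1},
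\[
\int_{\{|w|<N\}}|F||\nabla\zeta_j|\le C\ep+C_\ep(N+1)/j .
\]
Let $j\to\infty$, and then $\ep\to0$.

(ii) Let $\varphi_l$ be mollifications of $G\zeta_j$. By \eqref{dual}, with truncation level $2j$,
\[
\int X\cdot\nabla(G\zeta_j)=\lim_{l\to\infty}\int S\varphi_l\,d\mu .
\]
The functions $S\varphi_l$ are uniformly bounded, and they tend to $0$ at every point outside $E_{2j}$. On $E_{2j}$ they equal $\varphi_l$, and \eqref{G4} bounds them by $C\min\{1,(\Gamma_*+1)/M\}^\gamma$. Hence the limit does not exceed, in absolute value,
\[
\ep(M)=C\int_{\overline{Q_6}\cap\{\Gamma_*<\infty\}}\min\{1,(\Gamma_*+1)/M\}^\gamma\,d|\mu| ,
\]
which tends to $0$ by dominated convergence. Finally, $X\one_{\{|u|<N\}}\in L^{\widetilde B}$, and $\nabla\zeta_j\to0$ in $L^B$ by \eqref{G1}. So we may let $j\to\infty$.
\end{proof}

\begin{lemma}\label{cacc}
{\rm(i)} Fix $\theta\in(0,1)$, and let $\kappa=\theta t$. Then, as $t\to\infty$,
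\begin{equation}\label{wall}
\int_{Q_3\cap\{|w|<2\kappa,\ \Theta>t\}}D\le\varpi(\theta)\,\kappa+o(t),
\end{equation}
where $\varpi(\theta)\to0$ as $\theta\to0$. Under {\rm(N)} one can take $\varpi(\theta)=C\theta$.
\par\noindent{\rm(ii)} Fix $\delta\in(0,1)$, and let $t=\delta M$. Then, as $M\to\infty$,
\begin{equation}\label{mismatch}
\int_{Q_3\cap\{\Theta<2t,\ \Gamma>M\}}B(g)\le C\delta^pM+o(M),
\end{equation}
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
Let $\eta_1\in C_c^\infty(Q_4)$, with $0\le\eta_1\le1$ and $\eta_1=1$ on $Q_3$. For $\kappa\ge1$, let $\psi_\kappa$ be the odd function equal to $\min\{s,1\}(2\kappa-s)^+$ for $s\ge0$. Then $\psi_\kappa'=-1$ for $1<|s|<2\kappa$, and $|\psi_\kappa|,|\psi_\kappa'|\le2\kappa$.

(i) Apply Lemma \ref{test}(i) to $G=\psi_\kappa(w)\phi^2$, where $\phi=\eta_1(1-\zeta(2\Theta/t))$. We get
\[
\int_{\{|w|<2\kappa\}}D\phi^2\le C\kappa\int_{\{|w|<1\}}D\phi^2+C\kappa\int_{\{|w|<2\kappa\}}|F|\phi|\nabla\phi| .
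\]
Since $\phi\to0$ a.e., the first term on the right and the term containing $\nabla\eta_1$ are $o(t)$. Therefore
\[
\int_{\{|w|<2\kappa\}}D\phi^2\le C\theta\int_{\{|w|<2\kappa,\ \Theta<t\}}|F|\,g\,\phi+o(t).
\]
By \eqref{U} and \eqref{energy}, the right-hand side is at most $C(\ep+C_\ep\theta)\kappa+o(t)$ for every $\ep>0$. This proves \eqref{wall}. Under (N) we have $|F|g\le C\sqrt{DB(g)}+C$, so the right-hand side is at most $\frac12\int_{\{|w|<2\kappa\}}D\phi^2+C\theta^2t+o(t)$.

(ii) Apply Lemma \ref{test}(ii) to $G=\psi_t(u)\phi^m/(4t)$, where $\phi=\eta_1(1-\zeta(2\Gamma/M))$ and $m=s_B$. Discarding terms as above, we find that
\[
\int_{\{|u|<2t\}}B(|\nabla u|)\phi^m\le C\int_{\{|u|<2t,\ \Gamma<M\}}b(|\nabla u|)\phi^{m-1}\,\delta|\nabla\Gamma|+o(M).
\]
One has $b(s)\phi^{m-1}y\le\ep B(s)\phi^m+C_\ep B(y)$, as is seen by considering separately $y\le\ep\phi s$ and $y>\ep\phi s$. Hence the left-hand side is at most $C\int_{\{\Gamma<M\}}B(\delta|\nabla\Gamma|)+o(M)$. Now use \eqref{rv1} and \eqref{G1}, and repeat the argument for $v$.
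\end{proof}

On the set $\{|w|<\Theta/3\}$, the ratio $\rho=u/v$ lies in $(\frac12,2)$. There we define
\[
P=\big(\A(x,\nabla u)-\A(x,\rho\nabla v)\big)\cdot(\nabla u-\rho\nabla v)\ge0,
\]
and we set $P=0$ elsewhere.

\begin{lemma}\label{picone}
If {\rm(H)} holds, then
$\displaystyle\liminf_{T\to\infty}\frac1T\int_{\{T<\Theta<KT\}}P=0$ for every $K>1$.
\end{lemma}

\begin{proof}
Let $\rho=u_k^+/v_k^+\in[0,\infty]$, and set
\[
\psi_1(\rho)=\int_0^\rho\one_{(1/2,2)}(\tau)\,d\tau,\qquad\psi_2(\rho)=\int_\rho^\infty\tau^{p-1}\one_{(1/2,2)}(\tau)\,d\tau .
\]
Let $T\ge1$, and let $\beta$ be the function of $u_k^++v_k^+$ that equals $1$ on $[T,KT]$, vanishes outside $[T/2,2KT]$, and is affine in between. Test the equations for $u_k$ and $v_k$ with $\psi_1(\rho)\beta$ and $\psi_2(\rho)\beta$, respectively, and add. Note that $u_k>0$ where $\psi_1\ne0$, and $v_k>0$ where $\psi_2\ne0$. Hence \eqref{energy} bounds the terms containing $\nabla\beta$, and
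\[
\int_{\{1/2<\rho<2\}}\frac\beta{v_k}\,(X_k-\rho^{p-1}Y_k)\cdot(\nabla u_k-\rho\nabla v_k)\le C,
\]
with $C$ independent of $K$ and $T$. By (H), the scalar product is at least $P_k-\ep B(g_k)-C_\ep$. Moreover, the integral of $B(g_k)/\Theta_k$ over $\{T/2<\Theta_k<2KT\}$ is at most $C\log(4K)$. Choose $\ep=1/\log(4K)$, let $k\to\infty$, and argue in the same way for the negative parts. We obtain
\[
\limsup_{T\to\infty}\int_{\{T<\Theta<KT\}}P/\Theta\le C ,
\]
with $C$ independent of $K$. Replace $K$ by $K^j$, and split the range of $\Theta$ into $j$ intervals with ratio $K$. It follows that $\liminf_{T\to\infty}\int_{\{T<\Theta<KT\}}P/\Theta\le C/j$ for every $j$.
\end{proof}

\section{Proof of the main results}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorems \ref{thmdir} and \ref{thmneu}]
Existence follows from Proposition \ref{compact}, applied to smooth data satisfying \eqref{narrow}. The assertion on convergence in measure follows from the same proposition and uniqueness. So let $u$ and $v$ be as in Section 4.

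For $\eta\in C_c^\infty(\Omega)$, and for a Lipschitz function $h$ whose derivative has compact support, set
\[
\mathcal K(h,\eta)=\int_\Omega\eta\,h'(w)D+\int_\Omega h(w)F\cdot\nabla\eta .
\]

\step{1}{It suffices to show that $\mathcal K(h,\eta)=0$ for odd $h$.}
Given $\ep>0$, tightness provides $\eta$ with $0\le\eta\le1$ and $\int(1-\eta)\Lambda_k\le\ep$ for all $k$. Test the difference of the equations for $u_k$ and $v_k$ with $(1-\eta)T_j(w_k)$. By Fatou's lemma,
\[
\int_{\{|w|<j\}}(1-\eta)D\le j\ep+\int T_j(w)F\cdot\nabla\eta .
\]
If $\mathcal K(T_j,\eta)=0$, this means that $\int_{\{|w|<j\}}D\le j\ep$. Hence $D=0$, and $\nabla u=\nabla v$ a.e.\ by \eqref{mon}. The functions $T_j(w)\zeta(\Theta/N)$ converge to $T_j(w)$ as $N\to\infty$, and their gradients tend to $0$ in $L^1(\Omega)$ by \eqref{energy}. Thus $w$ is constant. In the Dirichlet case these functions belong to $W_0^{1,B}(\Omega)$, and $w=0$.

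\step{2}{Choice of the parameters.}
By a partition of unity, we may assume that $\eta\in C_c^\infty(Q_1)$. By Lemma \ref{test}(i), $\mathcal K(h,\eta)=0$ if $h$ has compact support. So $\mathcal K(h,\eta)$ takes one and the same value $\mathcal K$ for all odd $h$ with $h(\infty)=1$, and we have to prove that $\mathcal K=0$.

Fix integers $J,I\ge3$, and let $M\to\infty$ along a sequence. In case (i) we choose this sequence, by Lemma \ref{picone}, so that
\begin{equation}\label{Psmall}
\int_{\{4^{-J}M<\Theta<2JM\}}P=o(M).
\end{equation}
Define $\lambda\ge1$ on $Q_4$ by $b(\lambda)=b(1)+\mathcal M(|F^M|\one_{Q_4})$, and put $\mathcal E=B(\lambda)+B(g)$ and $N=JM$. By \eqref{max}, \eqref{T1} and \eqref{energy},
\[
|F^M|\le b(\lambda),\qquad\int_{Q_4}B(\lambda)\le CM,\qquad\int_{Q_4\cap\{\Theta<2N\}}\mathcal E\le CJM .
\]
By the pigeonhole principle, there is $\delta\in\{2^{-j}:J<j\le2J\}$ such that, with $t=\delta M$,
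\begin{equation}\label{pig1}
\int_{Q_4\cap\{t<\Theta<2t\}}B(\lambda)\le CM/J .
\end{equation}
Likewise, there is $\theta\in\{2^{-j}:I<j\le2I\}$ such that, with $\kappa=\theta t$,
\begin{equation}\label{pig2}
\int_\Sigma\mathcal E\le CJM/I,\qquad\text{where }\Sigma=Q_3\cap\{\kappa<|w|<2\kappa,\ t<\Theta<2N\}.
\end{equation}
Passing to a subsequence, we may assume that $\delta$ and $\theta$ do not depend on $M$. Let $h$ be odd, equal to $0$ on $[0,\kappa]$ and to $1$ on $[2\kappa,\infty)$, and affine in between. Set
\[
\chi=h(w),\qquad\phi=1-\zeta(\Theta/t),\qquad\beta=\phi\,\zeta(\Theta/N),\qquad\mathcal I=\int\eta\chi\,F^M\cdot\nabla\beta .
\]

\step{3}{For every $\ep>0$, with constants independent of $I$ and $J$,}
\begin{equation}\label{KI}
|\mathcal K-\mathcal I|\le C\big(\varpi(\theta)+\delta^{p-1}+\ep\big)+C_\ep/J+o(1).
\end{equation}
Lemma \ref{test}(i), with $G=\eta\chi(1-\phi)$, gives
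\[
\mathcal K=\int\eta\chi F\cdot\nabla\phi+\int\eta\phi\,h'(w)D+\int\phi\chi F\cdot\nabla\eta .
\]
By \eqref{wall}, the last two integrals are bounded by $C\varpi(\theta)+o(1)$. Next, $\nabla\beta=\nabla\phi+\nabla\zeta(\Theta/N)$, and $F^M=F$ on $\{\Gamma\le M\}$. Hence, with $\Sigma'=Q_3\cap\{t<\Theta<2t,\ \Gamma>M\}$,
\[
\Big|\mathcal I-\int\eta\chi F\cdot\nabla\phi\Big|\le\frac Ct\int_{\Sigma'}|F|g+\frac CM\int_{\Sigma'}b(\lambda)\frac g\delta+\frac CN\int_{Q_3\cap\{\Theta<2N\}}b(\lambda)g .
\]
The first term on the right is at most $C\delta^{p-1}+o(1)$, by \eqref{mismatch}. For the second one, \eqref{young} and \eqref{rv1} give
\[
b(\lambda)g/\delta\le C_\ep B(\lambda)+2\ep\delta^{-p}B(g)+\ep C_\delta .
\]
By \eqref{pig1} and \eqref{mismatch}, this term is at most $C_\ep/J+C\ep+o(1)$. The third one is at most $C_\ep/J+C\ep$, by \eqref{young} and \eqref{energy}. This proves \eqref{KI}.

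In Steps 4--6 we show that
\begin{equation}\label{goal}
\limsup_{M\to\infty}|\mathcal I|\le C_JI^{-1/2}.
\end{equation}
There, constants may depend on $J$ but not on $I$, so that $t\approx M\approx N$. Once \eqref{goal} is known, we let $M\to\infty$, $I\to\infty$, $J\to\infty$ and $\ep\to0$ in \eqref{KI}, in this order, and conclude that $\mathcal K=0$.

\step{4}{Inequality \eqref{goal} holds in case {\rm(i)}.}
Test the divergence-free field $F^M$ with $\eta\chi\beta\in W^{1,B}$. The term containing $\nabla\eta$ is $o(1)$, because $F^M$ is bounded in $L^q$ and $|\{\Theta>t\}|\to0$. Thus, in all cases,
\begin{equation}\label{first}
|\mathcal I|\le\frac C\kappa\int_\Sigma b(\lambda)|\nabla w|+o(1).
\end{equation}
On $\Sigma$ we have $|w|<\Theta/3$ and $|\rho-1|\le6\theta$. Therefore $|\nabla w|\le|\nabla u-\rho\nabla v|+6\theta g$. By \eqref{U},
\[
b(\lambda)|\nabla w|\le C(\ep+\theta)\mathcal E+C_\ep(P+1)\qquad\text{on }\Sigma .
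\]
Choose $\ep=\theta$. Then \eqref{pig2} and \eqref{Psmall} yield $|\mathcal I|\le C/I+o(1)$.

\step{5}{Assume {\rm(N)} and $p\le4$. Let $\mathcal W=b(\lambda)$ if $p\le2$, and $\mathcal W=\omega(\lambda)g$ if $2<p\le4$. Then}
\begin{equation}\label{Wint}
\frac1\kappa\int_\Sigma\mathcal W|\nabla w|\le CI^{-1/2}+o(1).
\end{equation}
We claim that, for every $\ep\in(0,1)$ and with $C$ independent of $\ep$,
\begin{equation}\label{Wpt}
\mathcal W|\nabla w|\le C\sqrt{D\,\mathcal E}+\ep\mathcal E+C_\ep .
\end{equation}
If $g\le\ep\lambda$, the left-hand side is at most $\ep B(\lambda)$. If $g>\ep\lambda$ and $g$ is bounded by a constant depending on $\ep$, then the left-hand side is bounded. So we may assume that $g>\ep\lambda$ and that $g$ is as large as we please, depending on $\ep$. By (N), it then suffices to check that $\mathcal W^2\le C\omega(g)\mathcal E$.

If $g\ge\lambda$, then $\mathcal W\le Cb(g)$, by \eqref{potter} when $p>2$, and $b(g)^2=\omega(g)B(g)$. If $\ep\lambda<g<\lambda$, then \eqref{rv} gives $B(\lambda)\le2(\lambda/g)^pB(g)$. Hence
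\[
\frac{\mathcal W^2}{\omega(g)B(\lambda)}\le
\begin{cases}2(\lambda/g)^{p-2}&\text{if }p\le2,\\ 2(\lambda/g)^{p-4}&\text{if }2<p\le4,\end{cases}
\]
and both expressions are at most $2$. This proves \eqref{Wpt}.

By \eqref{wall}, $\int_\Sigma D\le C\kappa^2/M+o(M)$. Integrate \eqref{Wpt} over $\Sigma$, with $\ep=\theta$. The Cauchy--Schwarz inequality and \eqref{pig2} give \eqref{Wint}. Together with \eqref{first}, this proves \eqref{goal} under (N) when $p\le2$.

\step{6}{Inequality \eqref{goal} holds in cases {\rm(ii)} and {\rm(iii)} when $p>2$.}
Let
\[
\mathcal V(y)=\int_{Q_1}|F^M(x)|\,|x-y|^{1-n}\,dx .
\]
Let $\Phi$ be the Newtonian potential of a mollification $Z$ of $\eta F^M$, so that $\Delta\Phi=Z$. Then
\[
Z_i=\sum_j\partial_jS_{ij}+\partial_i\dv\Phi,\qquad\text{where }S_{ij}=\partial_j\Phi_i-\partial_i\Phi_j .
\]
Since $\dv(\eta F^M)=F^M\cdot\nabla\eta$, we have $|S|+|\nabla\dv\Phi|\le C\mathcal V$, uniformly in the mollification parameter. Choose $\eta_2\in C_c^\infty(Q_3)$ equal to $1$ on $Q_2$, and let $\varphi=\eta_2\chi\,\zeta(\Theta/(2N))$. As $p>2$, both $\varphi$ and $\beta$ belong to $W^{1,2}$. The antisymmetry of $S$ gives
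\[
\int\varphi\sum_{i,j}\partial_jS_{ij}\,\partial_i\beta=-\int\sum_{i,j}S_{ij}\,\partial_j\varphi\,\partial_i\beta .
\]
Recall that $\nabla\beta=0$ outside $\{t<\Theta<2N\}$. On removing the mollification, we obtain
\begin{equation}\label{second}
|\mathcal I|\le\frac C{\kappa M}\int_\Sigma\mathcal V\,g\,|\nabla w|+\frac CM\int_{Q_3\cap\{\Theta<2N\}}\mathcal V\,g .
\end{equation}
For every $\ep>0$ one has $\mathcal V\le\ep b(\lambda)+C_\ep$, because $F^M$ is bounded in $L^1$. So the last term in \eqref{second} is $o(1)$.

Let $m=M$ in case (ii), and $m=1$ in case (iii). By \eqref{T2}, the mean of $|F^M|\one_{Q_4}$ over $\BB_r(y)$ is at most $Cb(m/r)$. We split the integral at $r=m/\lambda$, as in \cite{He}, and use \eqref{potter} with $2<p_1<p$. This gives
\[
\mathcal V\le C\int_0^{8R}\min\{b(\lambda),b(m/r)\}\,dr\le Cm\,\omega(\lambda)\qquad\text{in }Q_3 .
\]
In case (ii), inequality \eqref{goal} now follows from \eqref{second} and \eqref{Wint}. In case (iii), we have $\omega(\lambda)g^2\le C\mathcal E$ by \eqref{potter}, so the first term in \eqref{second} is at most $C/\kappa=o(1)$. The proof is complete.
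\end{proof}

\subsection{Non-uniqueness}

In this subsection $\Omega=\BB_1(0)$. We first show that it is enough to produce singular solutions.

\begin{lemma}\label{singular}
Assume \eqref{growth}--\eqref{indices}. Let $V$ be locally Lipschitz in $\overline\Omega\setminus\{0\}$, with $V(x)\to\infty$ as $x\to0$. Suppose that $Y=\A(x,\nabla V)\in L^1(\Omega)$ and $-\dv Y=c\delta_0$ for some $c>0$. Then problem \eqref{dir} with $\mu=c\delta_0$ has an approximable solution $v$, obtained from nonnegative data, such that $|v-V|\le\max_{\partial\Omega}|V|$.
\end{lemma}

\begin{proof}
Note that $\A(x,0)=0$, by \eqref{growth} and continuity. For large $j$, let $V_j=\min\{V,j\}$, which is Lipschitz, and let $\mu_j=-\dv\A(x,\nabla V_j)$. Test the equation for $V$ with $\varphi\min\{1,(j-V)^+/\ep\}$, where $\varphi\ge0$, and let $\ep\to0$. This shows that $\mu_j\ge0$. Since $V_j=V$ outside a neighborhood of $0$ that shrinks to the origin, $\mu_j$ has mass $c$ and is supported in the closure of that neighborhood.

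The solution $v_j\in W_0^{1,B}(\Omega)$ with datum $\mu_j$ satisfies $|v_j-V_j|\le\max_{\partial\Omega}|V|$, by comparison. Mollifications of $\mu_j$ converge to it in the dual norm, so the corresponding solutions converge to $v_j$ in $L^1$. A diagonal argument and Proposition \ref{compact} complete the proof.
\end{proof}

The next lemma is the finite-step version of the parametrization from \cite{RV} mentioned in Section 1. Let $\mathcal R=[0,1]\times[-1,1]$.

\begin{lemma}\label{crumple}
Let $a_0<1$. There exist an integer $N\ge2$ and a number $a\in(\max\{a_0,0\},1)$ with the following property. For every integer $k\ge0$ there is a piecewise affine homeomorphism $\Phi_k$ of $\mathcal R$, equal to the identity on $\partial\mathcal R$, such that
\[
|D\Phi_k(s,z)\xi|^2\approx m^{-2}\xi_1^2+\xi_2^2,\qquad\text{where }m=\max\{|z|,N^{-k}\}^a,
\]
with constants independent of $k$.
\end{lemma}

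\begin{proof}
Divide the unit square into nine equal squares. A \emph{tile} is the union of the central one with two of the four squares sharing a side with it. A tile meets the boundary of the unit square in two segments, which we label its entrance and its exit. Up to rotations there are three tiles: straight, turning left, and turning right. For each tile $T$, fix an orientation-preserving piecewise affine homeomorphism $\phi_T:\mathcal R\to T$ that maps the left and right sides of $\mathcal R$ affinely onto the entrance and the exit.

Let $N=3N'$, with $N'$ odd and large, and divide $T$ into square cells of side $1/N$. Join the midpoint of the entrance to the midpoint of the exit by a chain of distinct cells, consecutive ones sharing a side, as follows. In the first of the three squares of $T$, sweep the columns of cells alternately up and down, using only half of the first and of the last column. In the other two squares, follow the midline. The number of cells is $K=N'^2+N'+1$ for every tile. We define $a$ by $N^a=K/N$; it tends to $1$ from below as $N\to\infty$.

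In the $i$-th cell, inscribe the tile $T_i$, scaled by $1/N$, that joins the two sides crossed by the chain. A tile meets the boundary of its cell only in its entrance and exit. Hence $\bigcup_iT_i$ is a polygonal disc that meets $\partial T$ only in $\phi_T(\{0,1\}\times[-\frac1N,\frac1N])$.

Define $\psi_T=\phi_T$ on $\partial\mathcal R$. On $\mathcal R_i=[\frac{i-1}K,\frac iK]\times[-\frac1N,\frac1N]$, let $\psi_T$ be the rescaled copy of $\phi_{T_i}$. These definitions agree where they overlap. A piecewise affine homeomorphism between the boundaries of two polygonal discs extends to a piecewise affine homeomorphism of the discs \cite[Chapters 3 and 5]{Mo}. So $\psi_T$ extends over the two remaining rectangles to a piecewise affine homeomorphism of $\mathcal R$ onto $T$.

Let $\phi_T^0=\phi_T$. Let $\phi_T^{k+1}$ be equal to $\psi_T$ outside $\bigcup_i\mathcal R_i$, and to the rescaled copy of $\phi^k_{T_i}$ on $\mathcal R_i$. By induction, these are homeomorphisms onto $T$ with the same boundary values. Consider the region $N^{-l-1}<|z|<N^{-l}$ if $l<k$, or $|z|<N^{-k}$ if $l=k$. There,
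\[
D\phi_T^k=E\,\operatorname{diag}\big((K/N)^l,1\big),
\]
where $E$ belongs to a fixed finite set of invertible matrices, and $(K/N)^l\approx1/m$. It remains to take $\Phi_k=\phi_T^{-1}\circ\phi_T^k$ for one tile $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmfour}]
Let $\alpha=(n-p)/(p-1)>0$. Since $p>4$, we can choose $a$ and $N$ in Lemma \ref{crumple} so that $\kappa=a(p-3)-1>0$. We shall construct functions $U,W$ and vector fields $X,F$ such that
\begin{gather}
X\cdot\nabla U\approx|\nabla U|^p,\qquad|X|\approx|\nabla U|^{p-1},\qquad-\dv X=c_0\delta_0,\label{cU}\\
F\cdot\nabla W\approx|\nabla U|^{p-2}|\nabla W|^2,\qquad|F|\approx|\nabla U|^{p-2}|\nabla W|,\qquad\dv F=0,\label{cW}\\
0<|\nabla W|\le C|\nabla U|\quad\text{a.e.},\qquad|W|\le CU\approx|x|^{-\alpha},\label{cB}
\end{gather}
with $c_0>0$ and $W$ unbounded.

\step{1}{Coordinates.}
Let $\tau=-\log|x|$, and let $y\in[-\frac\pi2,\frac\pi2]$ be the latitude, so that $x_n=|x|\sin y$. Denote by $e_\tau,e_y$ the corresponding unit vectors, and set $c(y)=\cos^{n-2}y$. With a Lipschitz function $\Psi(\tau,y)$ that depends only on $y$ for $|y|\ge1$, associate the field
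\[
Z[\Psi]=\frac{e^{(n-1)\tau}}{c(y)}\big(\Psi_y\,e_\tau-\Psi_\tau\,e_y\big).
\]
Integration by parts in $(\tau,y)$ shows that
\begin{equation}\label{flux}
-\dv Z[\Psi]=|S^{n-2}|\big(\Psi(\tfrac\pi2)-\Psi(-\tfrac\pi2)\big)\delta_0 .
\end{equation}

For $j\ge0$, let $I_j=[2^{-j-1},2^{-j}]$, with midpoint $z_j$ and half-length $h_j=2^{-j-2}$. Fix an integer $l$ with $N^{l\kappa}\ge4$. Put $k_j=k_0+lj$ and $\delta_j=N^{-k_j}$, where $k_0$ will be chosen later. Tile $\R\times I_j$ with copies of $\mathcal R$ scaled by $h_j$, and apply the rescaled map $\Phi_{k_j}$ in each of them. Use the identity for $z=0$ and for $z\ge1$, and extend by reflection to $z<0$. We obtain a homeomorphism $(s,z)\mapsto(\tau,y)$ with Lipschitz inverse, such that $|s-\tau|\le1$ and $c(y)\approx c(z)$. Let $m$ be the even function given by
\[
m(z)=\max\{|z-z_j|/h_j,\ \delta_j\}^a\quad\text{on }I_j,\qquad m(z)=1\quad\text{for }z\ge1 .
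\]
By Lemma \ref{crumple}, $(ds/m,dz)$ is a positively oriented coframe that is uniformly equivalent to $(d\tau,dy)$. Given functions $f$ and $\Psi$ of $(s,z)$, set
\[
\mathbf a=e^{-\alpha s}(mf_s,\ f_z),\qquad\mathbf b=\frac{m^{2-p}}{c(z)}(\Psi_z,\ -m\Psi_s).
\]
Since $(\alpha+1)(p-1)=n-1$, and since $Z[\Psi]\cdot\nabla f$ is a positive multiple of the Jacobian of $(f,\Psi)$, we have
\begin{equation}\label{dict}
\begin{gathered}
|\nabla f|\approx e^{(\alpha+1)\tau}|\mathbf a|,\qquad|Z[\Psi]|\approx e^{(n-1)\tau}m^{p-2}|\mathbf b|,\\
Z[\Psi]\cdot\nabla f\approx e^{(n+\alpha)\tau}m^{p-2}\,\mathbf a\cdot\mathbf b .
\end{gathered}
\end{equation}
Take $U=e^{\alpha s}$ and $X=Z[\Psi]$ with $\Psi=\int_0^zm^{p-1}c\,dz'$. Then $\mathbf a=(\alpha m,0)$ and $\mathbf b=(m,0)$. So $|\nabla U|\approx me^{(\alpha+1)\tau}$, and \eqref{cU} follows from \eqref{flux} and \eqref{dict}.

\step{2}{Construction of $W$ and $F$.}
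Let $\rho=N^{-2l}/2$, choose $\ell>0$ with $e^{-2\ell}<\rho$, and set
\[
W_j(s)=\rho^je^{\alpha s}\exp\Big((-1)^j\ell\sin\frac{\alpha s}{2\ell}\Big).
\]
Then $W_j\approx W_j'\approx\rho^je^{\alpha s}$. The function $q_j=\rho^{-j}e^{-\alpha s}(W_j-W_{j+1})$ is periodic and depends only on the parity of $j$. It changes sign, by the choice of $\ell$. Let
\[
\tilde q_j=\frac{q_j^+}{\int q_j^+}-\frac{q_j^-}{\int q_j^-},
\]
the integrals being taken over a period. Then $\tilde q_j\approx q_j$, and $\tilde q_j$ has a bounded primitive $\widetilde Q_j$. None of these functions depends on $k_0$.

Next, let
\[
R_j=\int_{I_j}m^{3-p}\,dz\ge h_j\delta_j^{-\kappa},\qquad\varsigma(z)=\frac1{R_j}\int_{2^{-j-1}}^zm^{3-p}\,dz'\quad\text{for }z\in I_j .
\]
Our choice of $l$ and $\rho$ ensures that
\begin{equation}\label{Rj}
h_jR_j\ge\tfrac1{16}N^{k_0\kappa},\qquad\frac{\rho^jm^{2-p}}{R_j}\le\frac{\rho^j}{h_j\delta_j^{1+a}}\le4N^{2k_0}\quad\text{on }I_j .
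\end{equation}
Let $\phi_j$ vanish at the endpoints of $I_j$, be equal to $1$ where $|z-z_j|\le h_j/2$, and be affine in between. Let $r(z)=\rho^j$ on $I_j$, and $r(z)=1$ for $z\ge1$. For $z\in I_j$, define
\[
W=\varsigma W_j+(1-\varsigma)W_{j+1},\qquad\Psi=\int_0^zr\,m^{p-1}c\,dz'-\frac{\rho^j}{R_j}\phi_j(z)\widetilde Q_j(s).
\]
For $z\ge1$, let $W=W_0$ and omit the last term of $\Psi$. Extend $W$ as an odd function of $z$, and $\Psi$ as an even one. By \eqref{Rj}, $W$ is locally Lipschitz and $\Psi$ is Lipschitz. Set $F=Z[\Psi]$. Since $\Psi$ is even, \eqref{flux} gives $\dv F=0$.

For the pair $(W,\Psi)$ and $z\in I_j$, we compute
\[
\mathbf a=\rho^j\Big(m\,\rho^{-j}e^{-\alpha s}W_s,\ \frac{m^{3-p}}{R_j}q_j\Big),\qquad
\mathbf b=\rho^j\Big(m-\frac{m^{2-p}}{cR_j}\phi_j'\widetilde Q_j,\ \frac{m^{3-p}}{cR_j}\phi_j\tilde q_j\Big),
\]
where $\rho^{-j}e^{-\alpha s}W_s\approx1$. In the middle half of $I_j$, each component of $\mathbf b$ is comparable to the same component of $\mathbf a$. This is also true for $z\ge1$, where the second components vanish. In the rest of $I_j$ we have $m\ge\frac12$, and all terms containing $R_j$ are $O(\rho^j/(h_jR_j))$, with constants independent of $k_0$. By \eqref{Rj}, these terms are negligible if $k_0$ is large. Fix such a $k_0$. Then
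\[
\mathbf a\cdot\mathbf b\approx|\mathbf a|^2\approx|\mathbf b|^2\qquad\text{and}\qquad0<|\mathbf a|\le Cm
\]
for $z>0$, the last inequality being a consequence of \eqref{Rj}. By symmetry, the same holds for $z<0$. Now \eqref{cW} and \eqref{cB} follow from \eqref{dict}. The function $W$ is unbounded, since $W=W_0$ for $z\ge1$.

\step{3}{Construction of $L$.}
If two nonzero vectors satisfy $\xi\cdot\xi'\approx|\xi|^2\approx|\xi'|^2$, then
\[
I-\frac{\xi\otimes\xi}{|\xi|^2}+\frac{\xi'\otimes\xi'}{\xi\cdot\xi'}
\]
is a symmetric matrix with eigenvalues $\approx1$ that maps $\xi$ to $\xi'$. Write $\xi_0=\nabla U(x)$. By \eqref{cU} and \eqref{cW}, we thus obtain measurable symmetric matrices $\mathbb A(x)$ and $\mathbb M(x)$, with eigenvalues $\approx1$ and $\approx|\xi_0|^{p-2}$ respectively, such that
\[
\mathbb A\xi_0=(X\cdot\xi_0)^{(2-p)/p}X,\qquad\mathbb M\nabla W=F .
\]
The function $L_0(\xi)=\frac1p(\mathbb A\xi\cdot\xi)^{p/2}$ satisfies \eqref{hess}, and $\nabla L_0(\xi_0)=X$. Let
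\[
L_1(\xi)=L_0(\xi_0)+X\cdot(\xi-\xi_0)+\tfrac12\mathbb M(\xi-\xi_0)\cdot(\xi-\xi_0).
\]
Given $\ep_0>0$, take a smooth function $\phi$ with values in $[0,1]$, equal to $1$ near $0$ and to $0$ on $[\frac12,\infty)$, such that $t|\phi'(t)|+t^2|\phi''(t)|\le\ep_0$. A slowly changing function of $\log t$ will do. Set
\[
L=L_0+\phi\big(|\xi-\xi_0|/|\xi_0|\big)(L_1-L_0).
\]
Since $L_1-L_0$ and its gradient vanish at $\xi_0$,
\[
\nabla^2L=(1-\phi)\nabla^2L_0+\phi\,\mathbb M+O(\ep_0|\xi|^{p-2}).
\]
Hence \eqref{hess} holds if $\ep_0$ is small.

By \eqref{cB}, if $|\ep|$ is small, then $V_\ep=U+\ep W$ tends to $\infty$ at the origin and $\nabla_\xi L(x,\nabla V_\ep)=X+\ep F$ a.e. Divide $L$ by $c_0$. Lemma \ref{singular} provides approximable solutions $v_\ep$ with datum $\delta_0$ such that $v_\ep-V_\ep$ is bounded. They are pairwise distinct, because $W$ is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmbare}]
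Let $r=|x|$, $e=-x/r$, $\theta=x_n/r$ and $\lambda=b^{-1}(r^{1-n})$. Our assumption on $B$ gives $\lambda\ge c/r$. For small $\ep>0$, set
\[
U=\int_r^1b^{-1}(t^{1-n})\,dt,\qquad V=U+\ep(1-r)\theta,\qquad X=r^{1-n}e,\qquad Y=(1+\ep\theta)X .
\]
The functions $U$ and $V$ vanish on $\partial\Omega$ and tend to $\infty$ at the origin. Since $\theta$ has mean zero on spheres, $-\dv X=-\dv Y=|S^{n-1}|\delta_0$. By Lemma \ref{singular}, it suffices to find $\A$ with $\A(x,\nabla U)=X$ and $\A(x,\nabla V)=Y$ a.e.

Fix $x$ with $\theta\ne0$. We have $\nabla U=\lambda e$, $|\nabla V-\nabla U|\le C\ep\lambda$ and $(\nabla V-\nabla U)\cdot e=\ep\theta$. Label the pairs $(\nabla U,X)$ and $(\nabla V,Y)$ as $(\xi_\pm,X_\pm)$, in such a way that
\[
(\xi_+-\xi_-)\cdot e=\ep|\theta|>0,\qquad X_+-X_-=\ep|\theta|X .
\]
Choose an orthonormal basis with $e=n^{-1/2}\sum_ie_i$. Let $\phi$ be the odd function with
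\[
\phi(t)=b\big(\max\{\min\{2t,\lambda\},t/2\}\big)\qquad\text{for }t\ge0 .
\]
The field $\A_1(\xi)=n^{-1/2}\sum_i\phi(\sqrt n\,\xi\cdot e_i)e_i$ is continuous and monotone. It satisfies $\A_1(\xi)\cdot\xi\approx B(|\xi|)$ and $|\A_1(\xi)|\approx b(|\xi|)$. If $\ep$ is small, then $\A_1(\xi_\pm)=X$, because $\phi=b(\lambda)$ on $[\lambda/2,2\lambda]$.

The field $\A_0(\xi)=b(|\xi|)\xi/|\xi|$ is strictly monotone. For $\varsigma\in(0,1)$, put
\[
Z_\pm=X_\pm-\tfrac12X-\varsigma\A_0(\xi_\pm),\qquad N_1=Z_-,\qquad N_2=Z_+-Z_- .
\]
As $\varsigma\to0$, both $N_i$ tend to positive multiples of $e$. So we can choose $\varsigma=\varsigma(x)$ such that
\[
N_i\cdot\xi_\pm>\tfrac12\lambda|N_i|\quad(i=1,2),\qquad N_2\cdot\xi_-<N_2\cdot\xi_+ .
\]
Let $\psi_1,\psi_2:\R\to[0,1]$ be continuous and non-decreasing, with $\psi_i(t)=0$ for $t\le\frac14\lambda|N_i|$, and
\[
\psi_1(N_1\cdot\xi_\pm)=1,\qquad\psi_2(N_2\cdot\xi_-)=0,\qquad\psi_2(N_2\cdot\xi_+)=1 .
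\]
Define
\[
\A(x,\xi)=\tfrac12\A_1(\xi)+\varsigma\A_0(\xi)+\psi_1(N_1\cdot\xi)N_1+\psi_2(N_2\cdot\xi)N_2 .
\]
All the choices can be made measurably in $x$. The field $\A$ is strictly monotone, and $\A(x,\xi_\pm)=X_\pm$. The last two terms are monotone, vanish for $|\xi|\le\lambda/4$, and are bounded by $Cb(\lambda)$. Hence $\A(x,\xi)\cdot\xi\ge cB(|\xi|)$ and $|\A(x,\xi)|\le Cb(|\xi|)$, with constants independent of $x$. Multiplying $\A$ and $\mu$ by a constant, we obtain \eqref{growth}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACCZ} A. Alberico, I. Chlebicka, A. Cianchi and A. Zatorska-Goldstein, Fully anisotropic elliptic problems with minimally integrable data, \emph{Calc. Var. Partial Differential Equations} 58 (2019), no. 186.

\bibitem{BBGGPV} P. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre and J. L. V\'azquez, An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1995), 241--273.

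\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular variation}, Cambridge University Press, 1987.

\bibitem{BBEZ} A. Bj\"orn, J. Bj\"orn, S. Eriksson-Bique and X. Zhou, Uniqueness and nonuniqueness of $p$-harmonic Green functions on weighted $\mathbf R^n$ and metric spaces, arXiv:2505.19074.

\bibitem{BG} L. Boccardo and T. Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, \emph{J. Funct. Anal.} 87 (1989), 149--169.

\bibitem{BGO} L. Boccardo, T. Gallou\"et and L. Orsina, Existence and uniqueness of entropy solutions for nonlinear elliptic equations with measure data, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 13 (1996), 539--551.

\bibitem{Bo} V. I. Bogachev, \emph{Measure theory}, Vol. II, Springer, 2007.

\bibitem{BDF} D. Breit, L. Diening and M. Fuchs, Solenoidal Lipschitz truncation and applications in fluid mechanics, \emph{J. Differential Equations} 253 (2012), 1910--1942.

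\bibitem{Bu} V. I. Burenkov, \emph{Sobolev spaces on domains}, Teubner, 1998.

\bibitem{Ch} I. Chlebicka, Measure data elliptic problems with generalized Orlicz growth, arXiv:2008.02495.

\bibitem{CGZ} I. Chlebicka, F. Giannetti and A. Zatorska-Goldstein, Elliptic problems with growth in nonreflexive Orlicz spaces and with measure or $L^1$ data, arXiv:1807.11275.

\bibitem{CM} A. Cianchi and V. Maz'ya, Quasilinear elliptic problems with general growth and merely integrable, or measure, data, \emph{Nonlinear Anal.} 164 (2017), 189--215; arXiv:1708.07432.

\bibitem{CG} N. Clozeau and A. Gloria, Quantitative nonlinear homogenization: control of oscillations, arXiv:2104.04263.

\bibitem{DMOP} G. Dal Maso, F. Murat, L. Orsina and A. Prignet, Renormalized solutions of elliptic equations with general measure data, \emph{Ann. Scuola Norm. Sup. Pisa} 28 (1999), 741--808.

\bibitem{Da} A. Dall'Aglio, Approximated solutions of equations with $L^1$ data. Application to the $H$-convergence of quasi-linear parabolic equations, \emph{Ann. Mat. Pura Appl.} 170 (1996), 207--240.

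\bibitem{DKM} C. De Filippis, T. Kuusi and G. Mingione, SOLA are unique, arXiv:2612.27173.

\bibitem{DS} J. I. D\'iaz and J. E. Sa\'a, Existence et unicit\'e de solutions positives pour certaines \'equations elliptiques quasilin\'eaires, \emph{C. R. Acad. Sci. Paris} 305 (1987), 521--524.

\bibitem{DHM} G. Dolzmann, N. Hungerb\"uhler and S. M\"uller, Uniqueness and maximal regularity for nonlinear elliptic systems of $n$-Laplace type with measure valued right hand side, \emph{J. Reine Angew. Math.} 520 (2000), 1--35.

\bibitem{GIS} L. Greco, T. Iwaniec and C. Sbordone, Inverting the $p$-harmonic operator, \emph{Manuscripta Math.} 92 (1997), 249--258.

\bibitem{Ha} T. Hara, Uniqueness of renormalized solutions to the $p$-Laplace equation with measure data, arXiv:2612.27972.

\bibitem{He} L. I. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972), 505--510.

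\bibitem{KK} V. Kokilashvili and M. Krbec, \emph{Weighted inequalities in Lorentz and Orlicz spaces}, World Scientific, 1991.

\bibitem{Li} G. M. Lieberman, The natural generalization of the natural conditions of Ladyzhenskaya and Ural'tseva for elliptic equations, \emph{Comm. Partial Differential Equations} 16 (1991), 311--361.

\bibitem{Mo} E. E. Moise, \emph{Geometric topology in dimensions 2 and 3}, Springer, 1977.

\bibitem{RV} M. Romney and V. Vellis, Bi-Lipschitz embedding of the generalized Grushin plane into Euclidean spaces, \emph{Math. Res. Lett.} 24 (2017), 1177--1203.

\end{thebibliography}

\end{document}
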